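# Optimal Quantum Speedups for Eulerian Sparsification and Stationary Distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a quantum algorithm that computes an $\varepsilon$-approximate Eulerian sparsifier of an $n$-vertex, $m$-edge Eulerian graph in $\widetilde O(\sqrt{mn}/\varepsilon)$ time. This bound is optimal up to polylogarithmic factors. It extends a theorem of Apers and de Wolf from undirected to directed graphs, and yields an Eulerian Laplacian solver with the same runtime. We also compute every entry of the stationary distribution of an $n$-state Markov chain with polynomially bounded parameters, to relative error $\varepsilon$, in $\widetilde O(n^{3/2}/\varepsilon)$ time. The chain need not be reversible or rapidly mixing, and the dependence on $n$ is optimal.

Our sparsifier builds on the idea of Jambulapati, Sachdeva, Sidford, Tian and Zhao of perturbing edges independently and restoring degree balance by an electrical projection. Their projection needs the exact degrees inside each cluster, which cannot be read in sublinear time. We show that one global projection suffices if the edges near a few well-chosen vertices are oversampled.

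## 1 Introduction

Spectral sparsification replaces a graph by a sparse reweighted subgraph with nearly the same Laplacian [SS11]. A classical algorithm must in general read the whole graph to do so. Apers and de Wolf [AdW22] showed that a quantum algorithm can sparsify an undirected graph in $\widetilde O(\sqrt{mn}/\varepsilon)$ time, and that this is optimal. Quantum speedups for Laplacian systems and many cut problems follow.

For directed graphs and nonreversible Markov chains, the corresponding primitive is Eulerian sparsification [CKP+17]. Let $(V,E,w)$ be a weighted directed graph, and put $b_e=\mathbf 1_u-\mathbf 1_v$ for $e=(u,v)$. For $z\in\mathbb R^E$, define
$$\vec L(z)=\sum_{e=(u,v)}z_e\,b_e\mathbf 1_u^\top,\qquad L(z)=\sum_e z_e\,b_eb_e^\top .$$
We call $z$ a *circulation* if $\sum_e z_eb_e=0$. The graph is *Eulerian* if $w$ is a circulation. We write $L=L(w)$ and $\|x\|_L^2=x^\top Lx$.

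**Definition 1** (Eulerian sparsifier). A circulation $\hat w\in\mathbb R_{\ge0}^E$ is an *$\varepsilon$-approximation* of an Eulerian graph $(V,E,w)$ if
$$|x^\top\vec L(\hat w-w)\,y|\le\varepsilon\|x\|_L\|y\|_L\quad\text{for all }x,y\in\mathbb R^V .$$
An $\varepsilon$-approximation with small support is an *$\varepsilon$-approximate Eulerian sparsifier*.

Fast constructions split the graph into expanders [CKP+17], short cycles [CGP+18], or clusters of small effective resistance diameter [JSSTZ24, PSZZ26]. Each of them preserves the degree imbalance of every piece *exactly*. This obstructs a quantum speedup. Counting the edges at a vertex that belong to a given piece is as hard as computing a parity, which takes linearly many quantum queries [BBC+01]. To our knowledge, no $o(m)$-time quantum algorithm for Eulerian sparsification was known.

### 1.1 Our results

We show that Eulerian sparsification has the same quantum complexity as undirected sparsification. The model, described in Section 2, is that of [AdW22], with access to both the incoming and the outgoing edges of each vertex.

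**Theorem 2.** Let $\vec G$ be an Eulerian graph with $n$ vertices, $m\ge n$ edges and integer weights in $[1,\mathrm{poly}(n)]$, and let $\varepsilon\in(0,1)$. Algorithm 1 runs in $\widetilde O(\sqrt{mn}/\varepsilon)$ quantum time and w.h.p. returns an $\varepsilon$-approximate Eulerian sparsifier with $O(n\varepsilon^{-2}\log n)$ edges.

For $\varepsilon\ge\sqrt{n/m}$, this matches the query lower bound of [AdW22]. Running a classical solver on the sparsifier gives the following.

**Corollary 3** (Eulerian Laplacian solver). In the setting of Theorem 2, let $b$ be in the image of $\vec L=\vec L(w)$. In $\widetilde O(\sqrt{mn}/\varepsilon)$ quantum time one can compute a vector $x$ that w.h.p. satisfies $\|x-\vec L^\dagger b\|_L\le\varepsilon\|\vec L^\dagger b\|_L$.

A general Markov chain becomes Eulerian once its rows are scaled by its stationary distribution. Our second theorem computes that distribution.

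**Theorem 4.** Suppose we have query access to the transition matrix of an irreducible $n$-state Markov chain. Suppose its nonzero entries and its stationary probabilities $\pi_v$ are all at least $n^{-c}$, for a known constant $c$. For $\varepsilon\in(0,\frac12]$, in $\widetilde O(n^{3/2}/\varepsilon)$ quantum time one can compute $\hat\pi$ such that w.h.p. $e^{-\varepsilon}\le\hat\pi_v/\pi_v\le e^{\varepsilon}$ for every $v$.

The mixing time here may be any polynomial in $n$. For $\varepsilon=1/10$, the problem requires $\Omega(n^{3/2})$ quantum queries and $\Omega(n^2)$ classical queries (Section 9). We do not know whether the dependence on $\varepsilon$ in Theorem 4 is optimal.

| Problem | Method | Runtime | Model |
|---|---|---|---|
| Undirected sparsifier | [AdW22] | $\sqrt{mn}/\varepsilon$ | quantum |
| Eulerian sparsifier | [CKP+17, JSSTZ24, PSZZ26] | $m$ | classical |
| Eulerian sparsifier | **Theorem 2** | $\sqrt{mn}/\varepsilon$ | quantum |
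| Stationary distribution | [CKP+16, CKK+18] | $n^2$ | classical |
| Stationary distribution | **Theorem 4** | $n^{3/2}/\varepsilon$ | quantum |

*Table 1. Polylogarithmic factors are omitted. The last two rows assume matrix access.*

### 1.2 Overview of approach

The central observation of [JSSTZ24] is that projecting independent noise onto the circulations does not increase its variance. They project separately in each cluster. We project over the whole graph, because there the correct imbalance is known without any queries: it is zero.

A global projection leaves noise circulating along long cycles, where it can cause large spectral error. We control this noise by assigning a *tolerance* to each pair of a cluster and one of its vertices. Every circulation within these tolerances has small error, and the total cost of meeting them by Grover search is $\widetilde O(\sqrt{mn}/\varepsilon)$. Theorem 4 uses the same clusters together with a martingale argument.

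### 1.3 Related work

**Eulerian sparsifiers.** The best classical bounds are due to Peng, Sachdeva, Zhang and Zhao [PSZZ26], who refine [JSSTZ24]. They show that $O(n\varepsilon^{-2})$ edges suffice, and find $O(n\varepsilon^{-2}\log n)$ edges in nearly-linear time. Like them, we route the imbalance of one random edge set through another. Our bound on the noise inside a cluster is essentially that of [CKP+17].

**Quantum algorithms.** Apers and Gribling [AG23] extend [AdW22] to spectral approximation of tall matrices and to Lewis weights. These approximations concern positive semidefinite forms and have no exact linear constraints. Quantum walks [Sze04], linear system algorithms [HHL09] and quantum power methods [CGdW25] have runtimes that depend polynomially on an inverse gap or a condition number.

**Other tools.** Section 5 uses trimming [SW19] and a bottom-up sequence of non-nested partitions, as in [LRW25]. Our sampling rates are $\ell_1$ Lewis weights with a floor, computed by the iteration of Cohen and Peng [CP15]. Section 8 uses a directed analog of the $\ell_1$ bound for electrical flows in expanders [KM11], and reveals edges in random order, in the manner of [KS16].

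### 1.4 Roadmap

Section 2 lists the results we use, and Section 3 explains the main difficulty. Sections 4 and 5 construct the clusters and tolerances. Section 6 analyzes the projection. Sections 7 and 8 prove Theorems 2 and 4. Section 9 proves Corollary 3 and the lower bounds.

## 2 Preliminaries

**General notation.** The notation $\widetilde O$ hides $\mathrm{polylog}(n/\varepsilon)$ factors. "W.h.p." means with probability $1-n^{-c}$ for an arbitrarily large constant $c$. A positive number is *polynomially bounded* if it lies in $[n^{-O(1)},n^{O(1)}]$. For a vector $z$ and an index set $F$, we write $z(F)=\sum_{i\in F}z_i$.

**Graph matrices.** The matrix $B$ has rows $b_e^\top$, and $\nabla_ex=x_u-x_v$ for $e=(u,v)$. The effective resistance under weights $z$ is $\mathrm{ER}_z(e)=b_e^\top L(z)^\dagger b_e$, and similarly for any pair of connected vertices. It is the least $r$ such that $(\nabla_ex)^2\le r\,x^\top L(z)x$ for all $x$. For a circulation $z$ we have $\sum z_e(x_uy_u-x_vy_v)=0$, so
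$$x^\top\vec L(z)y=\sum_{e=(u,v)}z_e(\nabla_ex)\,y_u=-\sum_{e=(u,v)}z_e\,x_v\nabla_ey.\tag{1}$$
In particular, $\vec L(z)+\vec L(z)^\top=L(z)$.

**Concentration.** Let $X_i$ be independent mean-zero matrices of polynomial dimension with $\|X_i\|\le R$. Suppose $\sum\mathbb EX_iX_i^\top$ and $\sum\mathbb EX_i^\top X_i$ have norm at most $v$. Bernstein's inequality [Tro12] gives $\|\sum X_i\|=O(\sqrt{v\log n}+R\log n)$ w.h.p. Freedman's inequality [Fre75] gives the same bound for scalar martingales whose conditional variances sum to at most $v$.

**Quantum model.** Each vertex $v$ has a list of known length $k_v$ containing its incoming and outgoing edges with their weights, where $\sum_vk_v=2m$. The lists can be queried in superposition. Entries of weight zero are allowed and are not treated as edges, so matrix access is the case $m=n(n-1)$. Time counts queries, gates, and accesses to a quantum-readable classical memory (QRAM). All outputs are classical. A function of an edge is *evaluable* if it can be computed in $\widetilde O(1)$ time from the edge's endpoints, its weight and the memory.

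**Proposition 5** ([AdW22, Theorem 1], [SS11]). Let $z\ge0$ be evaluable, with polynomially bounded nonzero entries. In $\widetilde O(\sqrt{mn})$ quantum time one can w.h.p. compute:

1. an undirected graph $H$ with $\widetilde O(n)$ edges and polynomially bounded weights such that $\frac12L(z)\preceq L_H\preceq\frac32L(z)$;
2. evaluable estimates $r_e\in[\mathrm{ER}_z(e),4\mathrm{ER}_z(e)]$ for the edges with $z_e>0$.

Antiparallel edges are handled by sparsifying the edges with $u<v$ and those with $u>v$ separately.

**Proposition 6** (Quantum sampling, [AdW22, AG23]). Given a list of $k$ items with evaluable probabilities $p_i$, one can output a set containing each item $i$ independently with probability $p_i$, up to total variation error $n^{-c}$. The quantum time is $\widetilde O\big(\sqrt{k(1+\sum_ip_i)}\big)$ w.h.p.

**Classical subroutines.** We use two results on cuts and three on directed Laplacians.

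**Proposition 7** ([LNPS23]). Consider an undirected graph with polynomially bounded capacities $\kappa$. Each of the following can be computed w.h.p. in nearly-linear time.

1. *Expander decomposition.* Given a polynomially bounded vertex measure $\mu$, a partition that cuts capacity at most $10^{-3}$ times the total measure. For every part $U$ and every $S\subseteq U$, it satisfies $\kappa(S,U\setminus S)\ge\psi\min\{\mu(S),\mu(U\setminus S)\}$. Here $\psi=1/\mathrm{polylog}(n)\le1$.
2. *Fair cut.* Given a source and a sink, a cut separating them such that some feasible flow uses at least half the capacity of every cut edge, in the direction of the sink side.

The decomposition of [LNPS23] uses weighted degrees as the measure, and its runtime does not depend on the conductance parameter. To obtain item 1, add self-loops that raise the degrees to $M\mu$, for a large $M=\mathrm{poly}(n)$, and use conductance $\psi/M$.

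**Proposition 8.** For explicit graphs with polynomially bounded weights, the following take nearly-linear time and succeed w.h.p.

1. Computing an $\varepsilon$-approximate Eulerian sparsifier with $O(n\varepsilon^{-2}\log n)$ edges [PSZZ26, Theorem 1.3].
2. Solving an undirected or Eulerian Laplacian system to inverse-polynomial relative error in the $L$-norm [CKK+18, JSSTZ24].
3. Computing the stationary distribution of a chain with polynomial mixing time, to inverse-polynomial additive error [CKP+16, CKK+18].

## 3 Technical overview

This section is informal and is not used in the proofs.

**Long cycles.** Arrange $\ell$ groups of vertices in a ring, and join consecutive groups by many edges in both directions. Suppose the net flow around the ring changes by a $\delta$ fraction of the weight of a link. All degrees stay balanced, yet the spectral error is about $\delta\ell$. If we sample $s$ edges per link and project, then $\delta\approx1/\sqrt{s\ell}$ and the error is about $\sqrt{\ell/s}$. Thus the usual sampling rates fail on long rings.

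**Tolerances.** The net flow is the same across every link, so it suffices to measure one link $\ell$ times more accurately than the others. This takes $\ell^2$ times as many samples. With Grover search restricted to that link's vertices, it takes only $\ell$ times as long, which is the cost of all the other links together. Proposition 13 shows that such a choice of accuracies exists in every graph.

**Projection.** We route the imbalance electrically, using sampling variances as conductances. Accurately measured regions then have low conductance, so the correction barely disturbs them.

## 4 Cluster covers

In this section, we summarize a graph by a sparse graph of stars. As in [JSSTZ24], a cluster only needs to be well connected through the whole graph. We ask for a Poincaré inequality, which also bounds the effective resistances in each cluster.

**Definition 9** (Cluster cover). An *$\alpha$-cover* of $(V,E,w)$ consists of a family of *clusters* $C\subseteq V$, with each vertex in $O(\log n)$ of them, and an evaluable map assigning each edge $e$ to a cluster $C(e)$ that contains its endpoints.

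The *hub graph* $\Gamma$ has a node for each vertex and each cluster. For each $v\in C$ it has a *spoke* $a=(C,v)$, directed from $C$ to $v$, with a polynomially bounded weight $\gamma_a$. Let $E_a$ be the set of edges at $v$ assigned to $C$. Each edge lies in two such sets, which determine its two spokes. We require:

1. $w(E_a)\le\gamma_a$ for every spoke $a$.
2. If $x\in\mathbb R^V$ is extended by letting $x_C$ be the $\gamma$-weighted mean of $x$ on $C$, then
$$\mathcal E(x):=\sum_a\gamma_a(\nabla_ax)^2\le\alpha\|x\|_L^2.$$

We use the following form of Cheeger's inequality twice.

**Lemma 10.** Consider a graph with positive edge parameters $\gamma_a,c_a$ and capacities $\kappa_a=\sqrt{\gamma_ac_a}$. Let $\mu(v)\ge t\sum_{a\ni v}c_a$ for all $v$, and take the partition of Proposition 7(1). Given $x$, form $h$ by subtracting from $x$, on each part, a $\mu$-median of $x$ on that part. With $\mathcal E(x)=\sum_a\gamma_a(\nabla_ax)^2$, both
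$$\sum_v\mu(v)h_v^2\qquad\text{and}\qquad\sum_{a\text{ inside a part}}\kappa_a|\nabla_a(h^2)|$$
are at most $2\mathcal E(x)/(\psi^2t)$.

*Proof.* Let $S=\sum\mu(v)h_v^2$. Let $T=\sum\kappa_a|\nabla_ax|(|h_u|+|h_v|)$, summed over the edges $a=(u,v)$ inside parts. The second quantity in the lemma is at most $T$.

The function $h|h|$ has median zero on each part. Integrating the expansion bound over its level sets gives $\psi S\le T$. Cauchy–Schwarz gives $T\le\sqrt{\mathcal E(x)\cdot2S/t}$. Hence $S\le2\mathcal E(x)/(\psi^2t)$ and $T\le2\mathcal E(x)/(\psi t)$. ∎

**Proposition 11.** For evaluable, polynomially bounded weights $w$, not necessarily Eulerian, a $\mathrm{polylog}(n)$-cover can be computed w.h.p. in $\widetilde O(\sqrt{mn})$ quantum time.

*Proof.* We work in rounds. Let $z$ be the restriction of $w$ to the unassigned edges, and compute $H$ by Proposition 5. Apply Proposition 7(1) to the nonisolated vertices of $H$, with $\mu$ equal to the weighted degree $\deg_H$. Make each part $C$ a cluster, with $\gamma_{(C,v)}=2\deg_H(v)$, and assign to it all unassigned edges inside it. Item 1 holds because $L(z)\preceq2L_H$.

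The weight left unassigned is $\frac12\sum_C\mathbf 1_C^\top L(z)\mathbf 1_C$. This is at most twice the weight cut in $H$, and so at most $z(E)/2$. There are therefore $O(\log n)$ rounds. Storing the partitions makes $z$ and $C(e)$ evaluable.

Apply Lemma 10 with $t=1$ and with both edge parameters equal to the weights of $H$. Replacing medians by means only decreases a sum of squares, so each round contributes at most $6\psi^{-2}\|x\|_L^2$ to $\mathcal E(x)$. ∎

A cover splits the spectral error into a local part and a global part. For $z\in\mathbb R^E$, define the *flux* through a spoke $a=(C,v)$ and the *local form* by
$$\Phi_a(z)=\sum_{e\in E_a}z_e(b_e)_v,\qquad \mathrm{Loc}_z(x,y)=\sum_{e=(u,v)}z_e(\nabla_ex)(y_u-y_{C(e)}).$$

**Lemma 12.** If $z$ is a circulation, then $\Phi(z)$ is a circulation on $\Gamma$, and
$$x^\top\vec L(z)y=\mathrm{Loc}_z(x,y)-x^\top\vec L_\Gamma(\Phi(z))\,y.$$

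*Proof.* The fluxes at a vertex $v$ sum to $(B^\top z)_v=0$. The fluxes at a cluster sum to zero, since each of its edges contributes once with each sign. Therefore
$$x^\top\vec L_\Gamma(\Phi(z))y=\sum_{a=(C,v)}\Phi_a(z)(x_C-x_v)y_C=-\sum_{a=(C,v)}\Phi_a(z)\,x_vy_C=-\sum_ez_e(\nabla_ex)\,y_{C(e)}.\qquad∎$$

## 5 Tolerances for circulations

In this section, we choose how accurately each flux must be preserved. One should think of $c_a\gamma_a/\beta_a$ as the price of measuring the flux through $a$ to within $\beta_a$.

**Proposition 13.** Let $\Gamma$ be a graph with $\mathrm{poly}(n)$ edges, edge set $A$, and no isolated nodes. Let it have polynomially bounded weights $\gamma_a$ and prices $c_a$, and put $\mathcal E(x)=\sum_a\gamma_a(\nabla_ax)^2$. In $\widetilde O(|A|)$ classical time one can w.h.p. compute polynomially bounded tolerances $\beta_a\le\gamma_a$ such that:

1. $\sum_ac_a\gamma_a/\beta_a=O(\log n)\,c(A)$.
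2. For some $\chi=\mathrm{polylog}(n)$, every circulation $\varphi$ with $|\varphi_a|\le\beta_a$ for all $a$ satisfies
$$|x^\top\vec L_\Gamma(\varphi)y|\le\chi\sqrt{\mathcal E(x)\mathcal E(y)}\quad\text{for all }x,y.$$

*Proof.* Put $\kappa_a=\sqrt{\gamma_ac_a}$ and $t_j=50^{-j}\kappa(A)/c(A)$. We construct edge sets $F_0=A,F_1,F_2,\dots$ satisfying
$$\kappa(F_j)\le t_j\,c(A).\tag{2}$$

**Construction.** Given $F_j$, let $d_j(v)$ be the total capacity of its edges at $v$, and set
$$\mu_j(v)=d_j(v)+t_j\sum_{a\ni v}c_a.$$
This measure has total mass at most $4t_jc(A)$. Apply Proposition 7(1) to all of $\Gamma$, with capacities $\kappa$ and measure $\mu_j$.

Next, form a network from the edges inside the parts. Join each node $v$ to a source, with capacity equal to that of the edges from $v$ to other parts. Join $v$ to a sink with capacity $\mu_j(v)$. Compute a fair cut, and let $Z$ and $Y$ be the nodes of $\Gamma$ on its source and sink sides.

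A *core* is the intersection of $Y$ with a part. A *boundary edge* is an edge of $\Gamma$ that leaves a core. For $v\in Y$, let $o(v)$ be the capacity of the boundary edges at $v$. This equals the capacity of the fair cut's edges at $v$. Let $F_{j+1}$ consist of the boundary edges and the edges of $F_j$ inside $Z$.

The fair cut has capacity $o(Y)+\mu_j(Z)$, which is at least $\kappa(F_{j+1})$. Its capacity is at most twice the value of a feasible flow, and hence at most twice the total source capacity. So
$$\kappa(F_{j+1})\le4\cdot10^{-3}\cdot4t_jc(A)\le t_{j+1}c(A).$$
This proves (2), and shows that $F_J=\emptyset$ for some $J=O(\log n)$. Define
$$\beta_a=\min\Big\{\gamma_a,\ \min_{j:\,a\in F_j}t_j\kappa_a\Big\}.$$

**Price (item 1).** By (2) and the identity $c_a\gamma_a=\kappa_a^2$,
$$\sum_ac_a\gamma_a/\beta_a\le c(A)+\sum_{j<J}\kappa(F_j)/t_j\le(J+1)\,c(A).$$

**A trace inequality.** For $g\ge0$, put $\|g\|_j=\sum_v\mu_j(v)g_v+\sum_a\kappa_a|\nabla_ag|$. In the flow certifying fairness, each $v\in Y$ receives at least $o(v)/2$ across the cut, and passes it on along core edges and its sink edge. Multiply flow conservation at $v$ by $g_v$ and sum over $Y$. This gives
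$$\sum_{v\in Y}o(v)g_v\le2\sum_{a\text{ inside a core}}\kappa_a|\nabla_ag|+2\sum_{v\in Y}\mu_j(v)g_v.\tag{3}$$
Now consider $\sum_vd_{j+1}(v)g_v=\sum_{a=(u,v)\in F_{j+1}}\kappa_a(g_u+g_v)$. The edges inside $Z$ contribute at most $\sum_{v\in Z}\mu_j(v)g_v$. For a boundary edge with endpoint $u\in Y$, use $g_u+g_v\le2g_u+|\nabla_ag|$. With (3), we obtain
$$\sum_vd_{j+1}(v)g_v\le4\|g\|_j,\qquad\text{and hence}\qquad\|g\|_{j+1}\le5\|g\|_j.\tag{4}$$

**Approximating a vector.** Fix $x$ and put $x^0=x$. On $Z$, let $x^{j+1}=x^j$. On each core, let $x^{j+1}$ be a $\mu_j$-median of the original vector $x$ on the corresponding part. By induction, $\nabla x^j$ is supported on $F_j$.

Let $g_j=(x-x^j)^2$, entrywise, and let $W=\mathcal E(x)/\psi^2$. We claim that
$$t_j\|g_j\|_j\le3W,\qquad t_j\|g_{j+1}\|_j\le27W.\tag{5}$$
We have $g_{j+1}=g_j\mathbf 1_Z+h^2\mathbf 1_Y$, with $h$ as in Lemma 10. Every edge between $Z$ and $Y$ lies in $F_{j+1}$, so (4) gives $\|g_j\mathbf 1_Z\|_j\le5\|g_j\|_j$. By (3) and Lemma 10,
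$$\|h^2\mathbf 1_Y\|_j\le3\Big(\sum_{v\in Y}\mu_j(v)h_v^2+\sum_{a\text{ inside a core}}\kappa_a|\nabla_a(h^2)|\Big)\le12W/t_j.$$
Thus the first bound in (5) implies the second. The second, together with (4), gives $t_{j+1}\|g_{j+1}\|_{j+1}\le\frac5{50}\cdot27W\le3W$. Since $g_0=0$, the claim follows by induction.

For $a=(u,v)$ we have $(\nabla_ax^j)^2\le3\big((\nabla_ax)^2+g_j(u)+g_j(v)\big)$. Also $(x^j-x^{j+1})^2\le2(g_j+g_{j+1})$. So (4), (5) and the definition of $\beta$ give
$$\sum_{a\in F_j}\beta_a(\nabla_ax^j)^2=O(W),\qquad\sum_{a\in F_j\cup F_{j+1}}\beta_a\sum_{v\in a}(x^j_v-x^{j+1}_v)^2=O(W).\tag{6}$$

**Spectral error (item 2).** Define $y^j$ in the same way, and write $D(x,y)=x^\top\vec L_\Gamma(\varphi)y$. Since $F_J=\emptyset$, we have $D(x^J,y^J)=0$. Therefore
$$D(x,y)=\sum_{j<J}\Big(D(x^j,\,y^j-y^{j+1})+D(x^j-x^{j+1},\,y^{j+1})\Big).$$
Expand the first term by the first formula in (1). Only edges of $F_j$ contribute. Expand the second term by the second formula in (1). Only edges of $F_{j+1}$ contribute. By Cauchy–Schwarz and (6), each term is $O(\psi^{-2})\sqrt{\mathcal E(x)\mathcal E(y)}$. We may therefore take $\chi=O(J/\psi^2)$. ∎

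## 6 Variance bounds from electrical projection

In this section, we analyze independent sampling followed by a global projection. Fix an Eulerian graph, an $\alpha$-cover, and tolerances for its hub graph. Let $\sigma_e>0$ be *rates*, and put $\nu_e=w_e^2/\sigma_e$. We call the rates *admissible* if every edge satisfies
$$\sigma_e\ge q_e:=\max_{a:\,e\in E_a}\frac{w_e\gamma_a}{\beta_a^2}\qquad\text{and}\qquad w_e\sqrt{\mathrm{ER}_\nu(e)}\le5\sigma_e.\tag{7}$$

Draw two independent samples $S_1,S_2$, each containing every edge $e$ independently with probability $p_e=\min\{1,K\sigma_e\}$. For $e\in S_i$, put $w^i_e=w_e/p_e$ and $\nu^i_e=\nu_e/p_e$. Set both to zero outside $S_i$.

We route the imbalance of each sample through the other. Define
$$f^1=\mathrm{diag}(\nu^2)\,B\,L(\nu^2)^\dagger B^\top w^1,$$
where superscripts index the samples, and define $f^2$ symmetrically. The output is
$$\hat w=\tfrac12\big(w^1-f^1+w^2-f^2\big).\tag{8}$$

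**Lemma 14.** Let the rates be admissible, and let $\eta=\sqrt{(\log n)/K}$ be below a sufficiently small constant. Then w.h.p. $\hat w$ is an $O(\alpha\chi\eta)$-approximation of $w$, and $\frac14(w^1+w^2)\le\hat w\le w^1+w^2$.

*Proof.* Write $w^1_e=w_e(1+\delta_e)$ and $\xi=w^1-w$. The variables $\delta_e$ are independent with mean zero, and $\delta_e=0$ if $p_e=1$. In all cases, $|\delta_e|$ and $\mathbb E\delta_e^2$ are at most $1/(K\sigma_e)$. The first condition in (7) gives, for every spoke $a$ and every $e\in E_a$,
$$w_e/\sigma_e\le\beta_a^2/\gamma_a\le\beta_a\le\gamma_a,\qquad\nu(E_a)\le\beta_a^2.\tag{9}$$

**A single sample.** We claim that w.h.p., for all spokes $a$ and all vectors $x,y$:

- (a) $L(\nu^1)\succeq\frac12L(\nu)$;
- (b) $\nu^1(E_a)\le2\beta_a^2$;
- (c) $|\Phi_a(\xi)|=O(\eta)\beta_a$ and $w^1(E_a)\le2\gamma_a$;
- (d) $|\mathrm{Loc}_\xi(x,y)|=O(\eta)\sqrt{\mathcal E(x)\mathcal E(y)}$.

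Each follows from Bernstein's inequality. For (a), normalize by $L(\nu)^{\dagger/2}$ and use $\nu_e\mathrm{ER}_\nu(e)\le25\sigma_e$. The norm of each term and the variance are at most $25/K$. For (b), by (9), the terms $\nu_e\delta_e$ are bounded by $\beta_a^2/K$ and have total variance at most $\beta_a^4/K$. For (c), the terms $\pm\xi_e$ are bounded by $\beta_a/K$ and have total variance at most $\beta_a^2/K$.

For (d), put $X_a=\sqrt{\gamma_a}(x_v-x_C)$ for $a=(C,v)$, and define $Y$ from $y$ likewise. Then $\|X\|_2^2=\mathcal E(x)$. If $a(e)$ and $a'(e)$ are the spokes at the start and end of $e$, then
$$\mathrm{Loc}_\xi(x,y)=X^\top\Big(\sum_e\xi_e\frac{\mathbf 1_{a(e)}\mathbf 1_{a(e)}^\top}{\gamma_{a(e)}}-\sum_e\xi_e\frac{\mathbf 1_{a'(e)}\mathbf 1_{a(e)}^\top}{\sqrt{\gamma_{a'(e)}\gamma_{a(e)}}}\Big)Y.$$
Let $\gamma^*_e=\min\{\gamma_{a(e)},\gamma_{a'(e)}\}$. By (9), $|\xi_e|\le\gamma_e^*/K$ and $\mathbb E\xi_e^2\le w_e\gamma_e^*/K$. So in both sums every term has norm at most $1/K$. The variance matrices are diagonal, with entry at most $w(E_a)/(K\gamma_a)\le1/K$ at $a$. This proves (d). The same four bounds hold for the second sample.

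**The projection.** Condition on a second sample satisfying (a)–(c). Write $\tilde\nu$ and $\tilde w$ for its conductances and weights, and put $N=\mathrm{diag}(\tilde\nu)$ and $\tilde L=L(\tilde\nu)$. Since $w$ is Eulerian, $B^\top w^1=B^\top\xi$. By (a), this vector is in the image of $\tilde L$, so $B^\top f^1=B^\top\xi$.

Fix $\theta\in\mathbb R^E$. Let $g=\tilde L^\dagger B^\top N\theta$ and $s=\sqrt{g^\top\tilde Lg}$. Then
$$\langle\theta,f^1\rangle=\sum_e\xi_e\nabla_eg$$
is a sum of independent mean-zero terms. Its variance is at most $g^\top L(\nu)g/K\le2s^2/K$. By (a) and (7), each term is bounded by
$$\frac{w_e}{K\sigma_e}\sqrt{2\,\mathrm{ER}_\nu(e)}\;s\le\frac{5\sqrt2\,s}{K}.$$
Hence $|\langle\theta,f^1\rangle|=O(\eta s)$ w.h.p.

We apply this with two choices of $\theta$. The matrix $\Pi=N^{1/2}B\tilde L^\dagger B^\top N^{1/2}$ is an orthogonal projection. So, as in [JSSTZ24], it cannot increase the variance:
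$$s^2=\|\Pi N^{1/2}\theta\|_2^2\le\sum_e\tilde\nu_e\theta_e^2 .$$
For the signed indicator of $E_a$ that defines $\Phi_a$, this gives $s^2\le2\beta_a^2$ by (b). For $\theta=\mathbf 1_e$, (a) and (7) give
$$s^2=\tilde\nu_e^2\,\mathrm{ER}_{\tilde\nu}(e)\le50(\tilde\nu_e\sigma_e/w_e)^2=50\tilde w_e^2.$$
A union bound now yields, for all $a$ and $e$,
$$|\Phi_a(f^1)|=O(\eta)\beta_a,\qquad|f^1_e|=O(\eta)\tilde w_e.\tag{10}$$

**Spectral error.** By (c), we have $\sum\tilde w_e(\nabla_ex)^2\le4\mathcal E(x)$ and $\sum\tilde w_e(y_u-y_{C(e)})^2\le2\mathcal E(y)$. With (10) and Cauchy–Schwarz, this gives $|\mathrm{Loc}_{f^1}(x,y)|=O(\eta)\sqrt{\mathcal E(x)\mathcal E(y)}$.

The vector $z=\xi-f^1$ is a circulation with $|\Phi_a(z)|=O(\eta)\beta_a$. Combining (d), Lemma 12 and Proposition 13,
$$|x^\top\vec L(z)y|=O(\chi\eta)\sqrt{\mathcal E(x)\mathcal E(y)}=O(\alpha\chi\eta)\|x\|_L\|y\|_L.$$
The same holds with the samples exchanged, and $\hat w-w$ is the average of the two circulations. The entrywise bounds on $\hat w$ follow from (10) and its symmetric counterpart. ∎

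## 7 Eulerian sparsification in sublinear time

In this section, we compute admissible rates and show that the samples can be drawn quickly.

### 7.1 Computing the rates

**Lemma 15.** Given a cover and tolerances, in $\widetilde O(\sqrt{mn})$ quantum time one can w.h.p. compute evaluable, polynomially bounded, admissible rates with $\sigma_e\le5q_e+100\tau_e$. Here $\tau_e=\nu_e\mathrm{ER}_\nu(e)$, so $\sum_e\tau_e\le n$.

*Proof.* Start from $\sigma^{(0)}=q$. Given $\sigma^{(i)}$, apply Proposition 5 to the weights $w_e^2/\sigma_e^{(i)}$ to get estimates $r^{(i)}_e$, and set
$$\sigma^{(i+1)}_e=\max\Big\{q_e,\ w_e\sqrt{r_e^{(i)}}\Big\}.$$
Let $\rho_i=\max_e|\log(\sigma_e^{(i+1)}/\sigma_e^{(i)})|$, so that $\rho_0=O(\log n)$. The resistances in rounds $i$ and $i+1$ differ by a factor of at most $e^{\rho_i}$, and their estimates by a factor of at most $4e^{\rho_i}$. Thus $\rho_{i+1}\le\rho_i/2+\log2$.

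After $i=O(\log\log n)$ rounds we have $\rho_i\le\log5$, and all iterates so far are polynomially bounded. Return $\sigma=\sigma^{(i)}$. Then $\sigma_e\ge q_e$ and $w_e\sqrt{\mathrm{ER}_\nu(e)}\le\sigma_e^{(i+1)}\le5\sigma_e$, which is (7).

Also $\sigma_e\le5\sigma_e^{(i+1)}$. So either $\sigma_e\le5q_e$, or $\sigma_e^2\le100w_e^2\mathrm{ER}_\nu(e)$, which means $\sigma_e\le100\tau_e$. ∎

### 7.2 Complete sparsification algorithm

> **Algorithm 1:** QuantumSparsify$(\vec G,\varepsilon)$
>
> 1. Compute a cover and its hub graph $\Gamma$ (Proposition 11).
> 2. Compute tolerances for $\Gamma$, with prices $c_{(C,v)}=\sqrt{k_v}$ (Proposition 13).
> 3. Compute rates $\sigma$ (Lemma 15), and set $K=\Theta(\alpha^2\chi^2\varepsilon^{-2}\log n)$.
> 4. Let each edge $e=(u,v)$ be *owned* by the endpoint whose spoke attains the maximum defining $q_e$, with ties going to $u$.
> 5. For $i=1,2$, draw $S_i$ by applying Proposition 6 separately to each vertex's list, with probability $p_e$ for owned edges and $0$ for the others.
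> 6. Compute $\hat w$ from (8).
> 7. Return an $(\varepsilon/4)$-approximate sparsifier of $\hat w$ (Proposition 8).

*Proof of Theorem 2.* If $\varepsilon\le\sqrt{n/m}$, we can afford to read the graph and apply Proposition 8 directly. So assume otherwise.

**Runtime.** Steps 1–3 take $\widetilde O(\sqrt{mn})$ time, and step 4 only defines an evaluable rule. Put $\tau(v)=\sum_{e\ni v}\tau_e$. Since $w(E_a)\le\gamma_a$, Lemma 15 gives
$$\sum_{e\text{ owned by }v}p_e\le5K\sum_{a\ni v}(\gamma_a/\beta_a)^2+100K\tau(v).$$
By subadditivity of the square root, the time for step 5 is, up to polylogarithmic factors, at most
$$\sum_v\sqrt{k_v}+\sqrt K\sum_ac_a\frac{\gamma_a}{\beta_a}+\sqrt K\sum_v\sqrt{k_v\tau(v)}.$$
The first and third sums are $O(\sqrt{mn})$ by Cauchy–Schwarz. By Proposition 13, the middle sum is $O(\log^2n)\sum_v\sqrt{k_v}$. So step 5 takes $\widetilde O(\sqrt{mn}/\varepsilon)$ time. This also bounds $|S_1|+|S_2|$, and hence the time for the classical steps 6 and 7.

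**Correctness.** By Lemma 14, the exact vector (8) is an $(\varepsilon/8)$-approximation with nonzero weights in $[\frac14,\mathrm{poly}(n)]$. We compute it to inverse-polynomial accuracy using two undirected Laplacian solves. We then round it to $O(\log n)$ bits and route the remaining imbalance on a spanning forest of its support.

The result differs from (8) by a circulation $z$ with $\|z\|_1\le n^{-c}$, for a constant $c$ of our choice. In (1), we may shift $y$ so that it vanishes at one vertex of each component. Since $w\ge1$, this gives $|x^\top\vec L(z)y|\le\sqrt n\,\|z\|_1\|x\|_L\|y\|_L$. So the computed $\hat w$ is nonnegative, exactly Eulerian, and an $(\varepsilon/4)$-approximation.

By (1), $L(\hat w)\preceq(1+\varepsilon/2)L$. The error after step 7 is therefore at most $\frac\varepsilon4+\frac\varepsilon4(1+\frac\varepsilon2)\le\varepsilon$. ∎

## 8 Stationary distributions

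In this section, we prove Theorem 4. For strongly connected weights $w$, a positive vector $\pi$ is *stationary* if the flow $(\pi_uw_{uv})$ is a circulation. For a Markov chain, we take $w$ to be the off-diagonal transition probabilities.

### 8.1 Sensitivity of the stationary vector

By the Markov chain tree theorem [AT89], $\pi_r$ is proportional to the total weight $Z_r$ of the spanning trees directed towards $r$. Let $P_r(e)$ be the fraction of this weight that comes from trees containing $e$. Multiplying $w_e$ by $1+\delta$ multiplies $Z_r$ by $1+\delta P_r(e)$.

**Lemma 16.** Let $\pi$ be stationary for $w$, put $g_{uv}=\pi_uw_{uv}$, and fix $s,t\in V$. Let $x$ solve $\vec L(g)^\top x=\mathbf 1_t-\mathbf 1_s$.

1. If $w$ changes at rate $\dot w$, then $\log(\pi_s/\pi_t)$ changes at rate $\sum_{u\ne v}\pi_u\dot w_{uv}(x_u-x_v)$. In particular, $P_s(e)-P_t(e)=g_e\nabla_ex$.
2. If $y$ is obtained by truncating the entries of $x$ to an interval of length $h$, then $y^\top L(g)y\le2h$.
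3. $|x_u-x_v|\le2\mathrm{ER}_g(u,v)$ for all $u,v$, and $P_r(e)\le2g_e\mathrm{ER}_g(e)$ for all $r,e$.

*Proof.* The kernel of $\vec L(g)$ consists of the constant vectors, so $x$ exists. Let $\zeta$ be the derivative of $\log\pi$. Differentiating the stationarity equation gives $\vec L(g)\zeta=-\sum\pi_u\dot w_{uv}(\mathbf 1_u-\mathbf 1_v)$. Multiplying by $x^\top$ proves item 1.

For item 2, let $\Psi$ be a function whose derivative is the truncation map. It is convex and $\Psi'$ is $1$-Lipschitz, so
$$\Psi(x_v)-\Psi(x_u)+y_u(x_u-x_v)\ge\tfrac12(y_u-y_v)^2.$$
Sum this against the circulation $g$. The $\Psi$ terms cancel, leaving $\frac12y^\top L(g)y\le x^\top\vec L(g)y=y_t-y_s\le h$.

For item 3, truncate to the interval between $x_u$ and $x_v$, of length $h$. This gives $h^2\le2h\,\mathrm{ER}_g(u,v)$. For $e=(u,v)$ we have $P_u(e)=0$, so the bound on $P_r(e)$ follows from item 1 with $(s,t)=(r,u)$. ∎

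### 8.2 Refining an estimate

We show that each cluster contributes error in inverse proportion to its sampling rate, whatever its size. Small clusters can be numerous, so we sample them more heavily. With matrix access, they are also cheaper to search.

**Lemma 17.** Suppose we have matrix access to strongly connected weights $w$ with stationary distribution $\pi$, both polynomially bounded. Suppose we are given $\bar\pi$ within a factor $4$ of $\pi$ entrywise. For $\varepsilon\in(0,\frac12]$, we can w.h.p. compute $\pi$ to within a factor $e^{\varepsilon}$ entrywise in $\widetilde O(n^{3/2}/\varepsilon)$ quantum time.

*Proof.* We may assume $\varepsilon\ge n^{-1/2}$, since otherwise we can afford to read $w$ and proceed classically.

Put $f_{uv}=\pi_uw_{uv}$ and $\bar f_{uv}=4\bar\pi_uw_{uv}$, so that $f\le\bar f\le16f$. Compute an $\alpha$-cover for $\bar f$. Let $K=\Theta(\alpha^2\varepsilon^{-2}\log^4n)$, with a large constant, and let $K_C=Kn/|C|$. Keep each edge independently with probability
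$$p_e=\min\Big\{1,\ K_{C(e)}\max_{a:\,e\in E_a}\bar f_e/\gamma_a\Big\},$$
and give it weight $w_e/p_e$. Output the stationary distribution of the sample.

**Sampling time.** The probabilities in a cluster $C$ sum to at most $K_C|C|=Kn$. Applying Proposition 6 to the block $C\times C$ takes $\widetilde O(|C|\sqrt{Kn})$ time. Since $\sum_C|C|=O(n\log n)$, the total is $\widetilde O(n^{3/2}/\varepsilon)$.

**A stopped process.** Call an edge *uncertain* if $p_e<1$. For an edge with spokes $a,a'$, Cauchy–Schwarz gives $(\nabla_ex)^2\le(\gamma_a^{-1}+\gamma_{a'}^{-1})\mathcal E(x)$. So every uncertain edge satisfies
$$f_e\mathrm{ER}_f(e)\le32\alpha\,p_e/K_{C(e)}.\tag{11}$$

For the analysis, reveal the uncertain edges in uniformly random order. Let $w'$ be the current weights, in which unrevealed edges keep their original weight, and put $f'_{uv}=\pi_uw'_{uv}$. Call the state *good* if:

- (i) $L(f')\succeq\frac12L(f)$;
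- (ii) $w'$ is strongly connected and has a stationary vector $\pi'$ with $\pi\le\pi'\le2\pi$.

The initial state is good, and we stop at the first state that is not. By (11), Bernstein's inequality and a union bound, (i) holds for all prefixes of the order w.h.p.

Fix $s,t$ and a good state. Apply Lemma 16 to $w'$ and $\pi'$, obtaining $g$ and $x$. We have $L(g)\succeq\frac12L(f)$, and $g_e\le2f_e$ for unrevealed $e$.

**The contribution of a cluster.** Let $z$ be a $\gamma$-median of $x$ on $C$, and let $y$ be the truncation of $x$ to $[z,z+h]$. Let $M$ be the $\gamma$-mass of $\{v\in C:x_v>z+h\}$. The vertices of $C$ with $y_v=z$ have mass at least $M$. So Lemma 16(2) gives
$$Mh^2/2\le\mathcal E(y)\le32\alpha\,y^\top L(g)y\le64\alpha h.$$
Thus $M=O(\alpha/h)$, and the same bound holds below the median. The total mass of $C$ is at most $\mathrm{poly}(n)$, and so is the range of $x$, by Lemma 16(3). Integrating over $h$ gives
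$$\sum_{\substack{e\text{ unrevealed}\\C(e)=C}}g_e|\nabla_ex|\le2\sum_{v\in C}\gamma_{(C,v)}|x_v-z|=O(\alpha\log n).\tag{12}$$

**One step.** Suppose the next edge is $e$, in cluster $C$. Its weight is multiplied by $1+\delta$, where $\mathbb E\delta=0$ and both $|\delta|$ and $\mathbb E\delta^2$ are at most $1/p_e$. Lemma 16(3) and (11) give $P_r(e)/p_e=O(\alpha/K_C)$ for every $r$. In particular $|\delta P_r(e)|\le\frac12$, so every $Z_r$ stays positive and the graph stays strongly connected.

The increment of $\log(\pi'_s/\pi'_t)$ is
$$X=\log(1+\delta P_s(e))-\log(1+\delta P_t(e)),$$
and $|X|=O(\alpha/K)$. For $P$ between $P_s(e)$ and $P_t(e)$,
$$\Big|\frac{d}{dP}\,\mathbb E\log(1+\delta P)\Big|=\mathbb E\frac{\delta^2P}{1+\delta P}\le\frac{2P}{p_e}.$$
Also $\mathbb EX^2\le4(P_s(e)-P_t(e))^2/p_e$. Hence, conditional on $e$, both $|\mathbb EX|$ and $\mathbb EX^2$ are $O(\alpha/K_C)\,g_e|\nabla_ex|$.

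**Summing the steps.** If $R$ edges remain, then $e$ is uniform among them. We have $\sum_C1/K_C=O(\log n/K)$. By (12), the conditional drift and variance of this step are therefore $O(\alpha^2\log^2n/(KR))$. Summed over $R$, both are $O(\alpha^2\log^3n/K)$.

By Freedman's inequality and a union bound, w.h.p. every $\log(\pi'_s/\pi'_t)$ stays within $\varepsilon/2$ of its initial value, up to and including the stopping time. So (ii) never fails, and the process runs to the end. After normalization, the stationary distribution of the sample is within a factor $e^{\varepsilon/2}$ of $\pi$.

Finally, scale the sampled weights by a common factor and add self-loops to obtain a lazy chain. Its nonzero stationary flows are polynomially bounded, so its conductance and its mixing time are too. Proposition 8(3) computes its stationary distribution to the remaining accuracy, in time nearly linear in the sample size. ∎

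### 8.3 Removing the initial estimate

*Proof of Theorem 4.* Fix a state $o$. Form $w^\lambda$ by adding weight $\lambda$ to both edges between $o$ and every other state, and let $\pi^\lambda$ be its stationary distribution. We follow $\pi^\lambda$ as $\lambda$ decreases from $4n$ to $\lambda_0=n^{-2c-2}/16$, and then pass to $\lambda=0$.

**Large $\lambda$.** Balance at $v\ne o$ gives $|\pi_v^\lambda-\pi_o^\lambda|\le1/\lambda$. So $\pi^{4n}$ is within a factor $2$ of uniform.

**Intermediate $\lambda$.** The balance equations give $(n\lambda+1)\pi_o^\lambda\ge\lambda(1-\pi_o^\lambda)$ and $(\lambda+1)\pi_v^\lambda\ge\lambda\pi_o^\lambda$. So $\pi^\lambda$ is polynomially bounded for $\lambda\in[\lambda_0,4n]$.

Apply Lemma 16 to $w^\lambda$, and truncate $x$ to $[x_o-h,x_o+h]$. The added edges $(u,v)$ with $|x_u-x_v|\ge h$ then carry total added flow $\sum\lambda\pi^\lambda_u\le4/h$. Integrating over $h$ as in (12), Lemma 16(1) gives
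$$\Big|\frac{d\log(\pi^\lambda_s/\pi^\lambda_t)}{d\log\lambda}\Big|=O(\log n).$$
We can therefore go from $4n$ to $\lambda_0$ in $O(\log^2n)$ geometric steps, each changing $\pi^\lambda$ by a factor of at most $2$.

**Small $\lambda$.** As long as $\pi^\lambda\ge\pi/2$, every original edge carries flow at least $n^{-2c}/2$. All effective resistances are then at most $2n^{2c+1}$. Lemma 16 bounds the derivative of $\log(\pi_s^\lambda/\pi_t^\lambda)$ in $\lambda$ by $8n^{2c+2}$. By continuity, $\pi^\lambda$ stays within a factor $e^{1/2}$ of $\pi$ throughout $[0,\lambda_0]$.

Start from the uniform vector. Apply Lemma 17 with accuracy $\frac12$ at each positive value of $\lambda$ in turn, and with accuracy $\varepsilon$ at $\lambda=0$. Each output is within a factor $4$ of the next stationary distribution, as the lemma requires. ∎

## 9 Applications and lower bounds

**Eulerian Laplacian systems.** We prove Corollary 3. Let $\hat w$ be an $\varepsilon'$-approximate sparsifier, with $\varepsilon'=\varepsilon/10$. Put $x^*=\vec L(w)^\dagger b$ and $d=\vec L(\hat w)^\dagger b-x^*$. The two Eulerian graphs have the same components, so their Laplacians have the same image, and $\vec L(\hat w)d=\vec L(w-\hat w)x^*$. By (1),
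$$(\tfrac12-\varepsilon')\|d\|_L^2\le d^\top\vec L(\hat w)d\le\varepsilon'\|d\|_L\|x^*\|_L.$$
Hence $\|d\|_L\le\frac\varepsilon4\|x^*\|_L$. Solving the sparse system by Proposition 8(2) proves the corollary. ∎

**PageRank.** A chain that restarts uniformly with probability $\rho$ has all transition and stationary probabilities at least $\rho/n$. Theorem 4 therefore computes all PageRank scores to relative error $\varepsilon$ in $\widetilde O(n^{3/2}/\varepsilon)$ time, for any $\rho\ge1/\mathrm{poly}(n)$.

**Optimality of Theorem 2.** For $\varepsilon\ge\sqrt{n/m}$, constructing an undirected $\varepsilon$-spectral sparsifier requires $\widetilde\Omega(\sqrt{mn}/\varepsilon)$ quantum queries [AdW22, Theorem 2]. Replacing each undirected edge by two opposite edges gives an Eulerian graph. By (1), any $\varepsilon$-approximation of it satisfies $(1-2\varepsilon)L\preceq L(\hat w)\preceq(1+2\varepsilon)L$. So the lower bound carries over.

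**Optimality of Theorem 4 in $n$.** Given $M\in\{0,1\}^{N\times N}$, take states $o,u_1,\dots,u_N,v_1,\dots,v_N$. Include both transitions between $o$ and every other state, and the transition $u_i\to v_j$ whenever $M_{ij}=1$. Give each transition probability $1/(2N)$, and put the remaining probability on self-loops.

All stationary probabilities are polynomially bounded, and balance at $u_i$ gives
$$\frac{\pi_{u_i}}{\pi_o}=\frac1{1+\sum_jM_{ij}}.$$
So the output for $\varepsilon=1/10$ determines the OR of every row of $M$.

Our algorithm never reads the diagonal, but here the diagonal would reveal the row sums. To hide them, give each $u_i$ an extra transition of probability $1/(2N)$ to a new state $v'_j$ whenever $M_{ij}=0$. Let each $v'_j$ move to $o$ with probability $1/(2N)$, and be entered from $o$ with the same probability as $v_j$. Halve all off-diagonal probabilities so that the rows remain stochastic. The diagonal is now independent of $M$, every entry depends on at most one bit of $M$, and $\pi_{u_i}=\pi_o/(N+1)$. Finally, divide the probability of each transition $o\to v_j$ by $N+1$. Balance at $v_j$ gives
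$$\frac{\pi_{v_j}}{\pi_o}=\frac{1+\sum_iM_{ij}}{N+1},$$
so the output now determines the OR of every column of $M$, even with the diagonal available.

Computing the parity of these $N$ ORs takes $\Omega(N^{3/2})$ quantum queries, by composition of adversary bounds [HLŠ07]. Classically it takes $\Omega(N^2)$ queries, since changing any entry of the zero matrix changes the answer.
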